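\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat\mu}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\hW}{\widehat W}

\title{A note on the Conley conjecture for Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Suppose that the boundary of a Liouville domain with vanishing first Chern
class carries a periodic Reeb flow of negative index. We show that every Reeb
flow for this contact structure, degenerate or not, has infinitely many simple
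closed orbits. The same is true for index zero if the boundary has no first
cohomology mod~$2$. This proves the contact Conley conjecture for the links of
all non-rational isolated weighted homogeneous hypersurface singularities of
complex dimension at least three.
\end{abstract}
\parindent=0pt
\parskip=4pt

\section{Introduction}\label{sec:intro}

Let $(Y,\xi)$ be a closed connected cooriented contact manifold of dimension
$2n-1\ge3$. To a contact form $\alpha$ for $\xi$ belongs the {\em Reeb vector
field} $R$, defined by $\alpha(R)=1$ and $d\alpha(R,\cdot)=0$. We write
$\phi^t$ for its flow. A closed orbit is {\em simple} if it is not a multiple
cover of a shorter one.

A {\em Liouville filling} of $(Y,\xi)$ is a compact connected exact symplectic
manifold $(W,d\lambda)$ with boundary $Y$ such that the Liouville vector field
points outwards and $\lambda|_Y$ defines $\xi$. All fillings below have
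$c_1(W)=0$, and we fix a trivialization of the canonical bundle. Each closed
orbit then has a {\em mean index} $\hmu\in\R$, see~\cite{SZ}. Like the period,
the mean index is multiplied by $k$ when we pass to the $k$-th iterate.

A contact form is called {\em Besse} if its Reeb flow is periodic. We scale it
so that $\phi^1$ is the identity. The orbits of period $1$ then have a common
mean index $\Delta$, which we call the {\em index} of the form. Connection
forms on prequantization circle bundles are Besse. Further examples live on the
{\em links}
$$
   Y_f=\{z\in\C^{n+1}\mid f(z)=0,\ |z|=1\}
$$
of weighted homogeneous polynomials $f$ with an isolated singularity, positive
integer weights $w_0,\dots,w_n$ and degree $d$. Here the Reeb flow is the
weighted circle action and the Milnor fibre is a Liouville filling. The residue
of $dz_0\wedge\dots\wedge dz_n/f$ trivializes the canonical bundle, and its
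weight gives
\begin{equation}\label{eq:link}
   \Delta=2(w_0+\dots+w_n-d),
\end{equation}
cf.~\cite{KvK}. The singularity is rational precisely if $\Delta>0$.

For $\Delta>0$, the same contact structure may carry Reeb flows with only
finitely many simple closed orbits, as irrational ellipsoids show. The cases
$\Delta=0$ and $\Delta<0$ are the contact analogues of Calabi--Yau and negative
monotone symplectic manifolds, on which every Hamiltonian diffeomorphism has
infinitely many periodic orbits~\cite{GG-CY,GG-neg}. The corresponding
assertion for Reeb flows is known as the {\em contact Conley conjecture},
see~\cite{GG-survey,GGM1}. Our main result establishes it in the presence of a
Liouville filling.

\begin{theorem}\label{thm:main}
Let $(Y,\xi)$ have a Liouville filling with $c_1=0$ and a Besse form of index
$\Delta$. Assume that one of the following holds:
\begin{itemize}
\item[{\rm (i)}] $\Delta<0$.
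\item[{\rm (ii)}] $\Delta=0$ and $H^1(Y;\Z/2)=0$.
\end{itemize}
Then every contact form for $\xi$ has infinitely many simple closed Reeb
orbits.
\end{theorem}

Links are simply connected for $n\ge3$ by~\cite{Mi}, so~\eqref{eq:link} gives
the following.

\begin{cor}\label{cor:links}
If $n\ge3$ and $w_0+\dots+w_n\le d$, then every contact form for the canonical
contact structure on $Y_f$ has infinitely many simple closed Reeb orbits.
\end{cor}

This covers the Brieskorn manifolds $\Sigma(a_0,\dots,a_n)$ with
$\sum1/a_j\le1$, for instance $\Sigma(2,5,7,9)\cong S^5$. It also covers the
Hopf circle bundles over smooth hypersurfaces of degree at least $n+1$ in
$\C P^n$, for instance over a quartic K3 surface.

The proof uses the {\em symplectic homology} ring $SH_*(W)$. We take
coefficients in $\Z/2$ and grade by the Conley--Zehnder index minus $n$, so
that the product has degree zero. Theorem~\ref{thm:main} follows from a
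computation for Besse forms, Theorem~\ref{thm:besse} below, and a general
obstruction.

\begin{theorem}\label{thm:finite}
Let $W$ be a Liouville filling of $(Y,\xi)$ with $c_1(W)=0$. If some contact
form for $\xi$ has only finitely many simple closed Reeb orbits, then every
class of negative degree in $SH_*(W)$ is nilpotent, and $SH_0(W)$ is finite
dimensional.
\end{theorem}

\begin{remark}
In dimension three the finiteness question is answered by the two or infinity
theorem~\cite{CGHHL}. In higher dimensions the contact Conley conjecture was
proved for nondegenerate forms on prequantization bundles with aspherical base
in~\cite{GGM1,GS}. For monotone and negative monotone bases, and related Besse
manifolds, \cite{GGM2,AM} give finite lower bounds on the number of orbits. The
Gromoll--Meyer type theorems of~\cite{Mc,HM} require unbounded Betti numbers in
degrees tending to $\pm\infty$, which does not happen in
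Theorem~\ref{thm:main}. Two recent results are closer. By~\cite{CGG}, a
nondegenerate Reeb flow on the standard sphere with an orbit of negative mean
index has infinitely many simple orbits. In~\cite{FP}, infinitely many orbits
are found in unit cotangent bundles under a topological condition on the base.
To our knowledge, Corollary~\ref{cor:links} is new for both signs in
Theorem~\ref{thm:main}.
\end{remark}

\begin{remark}
One step resembles an argument of Bourgeois, Cieliebak and Ekholm~\cite{BCE}. They use an
operation on contact homology to compare the order of the closed orbits by
action with their order by degree. Passing to the limit along high iterates
makes periods and mean indices proportional, and the index formulas then
determine the orbits. We make a similar comparison along the powers of a single
class, with the product as the operation. In negative degrees the two orders
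are opposite, and proportionality forces equality in the basic index estimate.
This step is the Reeb counterpart of an argument of Ginzburg and
G\"urel~\cite{GG-neg}.

Equality means that the orbits involved are symplectically degenerate maxima in
the sense of Hingston and Ginzburg~\cite{Hi,Gi}. The known results for Reeb
flows assume that such a maximum is a simple orbit~\cite{GHHM}, or that its
homology class is not torsion~\cite{FP}. Neither can be arranged here, and
Proposition~\ref{prop:drop} takes their place. It rests on Ostrover's
displacement trick~\cite{Os}, in the spirit of the fact that displaceable sets
are not heavy~\cite{EP}.
\end{remark}

\begin{remark}
We do not treat prequantization bundles without a Liouville filling, or the
case $\Delta=0$ and $H^1(Y;\Z/2)\neq0$. We expect that the conclusion of
Theorem~\ref{thm:main} holds for every Besse manifold of dimension at least
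three and index $\Delta\le0$.
\end{remark}

\section{Symplectic homology}\label{sec:SH}

This section fixes the setup, states the standard facts that we use, and
produces the required classes for Besse forms.

Let $\hW=W\cup[1,\infty)\times Y$ be the completion, with $\lambda=r\alpha$ on
the cylinder. Every contact form for $\xi$ arises in this way after moving the
boundary inside $\hW$, and this does not change the ring $SH_*(W)$. Our
conventions for a Hamiltonian $G:\R/\Z\times\hW\to\R$ are
$$
   d\lambda(X_G,\cdot)=-dG,\qquad
   \mathcal A_G(\gamma)=\int\gamma^*\lambda-\int_0^1G(t,\gamma(t))\,dt.
$$
A nondegenerate minimum of a $C^2$-small Hamiltonian has degree $0$.

We call $G$ {\em admissible} if $G=\sigma r+b$ outside a compact set, where no
positive integer multiple of the {\em slope} $\sigma>0$ is the period of a
closed Reeb orbit. The $j$-th iterate of $G$ is $G^{(j)}(t,w)=jG(jt,w)$. Floer
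homology at a slope $\sigma$ which is not a period depends only on $\sigma$, up
to canonical isomorphism. We denote it by $SH^\sigma$, and $SH_*(W)$ is the
direct limit of these finite dimensional spaces. For small $\eps>0$ we have
$SH^\eps_d=H^{-d}(W)$. Define
$$
   T(a)=\inf\{\sigma\mid a\text{ is in the image of }SH^\sigma\},\qquad
   a\in SH_*(W),
$$
$$
   c(x;G)=\inf\{t\mid x\text{ is in the image of }HF^{<t}(G)\},\qquad
   0\ne x\in HF(G).
$$

A {\em radial} Hamiltonian $H$ is an admissible one which vanishes on $W$ and
equals $h(r)$ on the cylinder, with $h''>0$ on $(1,2)$ and $h'=\sigma$ on
$[2,\infty)$. Define $g:[0,\sigma]\to\R$ by $g(h'(r))=rh'(r)-h(r)$. Then
$g(0)=0$ and $1\le g'\le2$. A closed Reeb orbit of period $T<k\sigma$ gives
$1$-periodic orbits of $kH$ of action $kg(T/k)$.

The next three facts can be found in~\cite{Vi,Sc,AS,Ri,CO}.

\begin{itemize}
\item[(F1)] The number $c(x;G)$ lies in the action spectrum of $G$, which is
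compact and nowhere dense. If $G-G'$ has compact support, then
$$c(x;G')-c(x;G)\le\int_0^1\max(G-G')\,dt.$$

\item[(F2)] The pair-of-pants product is compatible with continuation maps and
satisfies
$$
   T(ab)\le T(a)+T(b),\qquad c(x^j;G^{(j)})\le j\,c(x;G).
$$
For autonomous $H$ and small nondegenerate perturbations of $H$ and $2H$, the
product on chains is commutative up to a homotopy $\cup_1$,
$$
   \p(x\cup_1y)=\p x\cup_1y+x\cup_1\p y+xy+yx.
$$
Both operations exceed the sum of the actions of their inputs by an arbitrarily
small amount.

\item[(F3)] If $H$ is radial and $T<k\sigma$ is not a period, then
$HF^{<kg(T/k)}(kH)\cong SH^T$, compatibly with products and with the maps to
$SH_*(W)$.
\end{itemize}

We also need local Floer homology~\cite{Fl,SZ,Gi,Mc} and its
product~\cite{Ci}. These are often stated for isolated points. Their
construction uses only that solutions of small energy stay in an isolating
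neighbourhood, so it applies to every compact connected isolated set $\Gamma$
of fixed points, cf.~\cite{Fl,Mc}.

\begin{itemize}
\item[(F4)] Suppose that an action window contains a single critical value,
attained on finitely many such sets. Then the Floer homology of the window is
the sum of their local homologies. For autonomous $H$, the product of the
windows at $c$ into the window of $2H$ at $2c$ is the sum of the local
products. Classes belonging to different sets multiply to zero.

\item[(F5)] Local homology and the local product depend, up to a shift of
degree, only on the germ of the time-one map along $\Gamma$. They are invariant
under deformations of this germ for which $\Gamma$ remains the fixed set of the
map and of its square in a fixed neighbourhood. For a $C^2$-small autonomous
Hamiltonian $K$ they are the local Morse homology of $-K$ and its intersection
product.
\end{itemize}

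The local Morse homology of a function in degree $2n$ is nonzero exactly if the
function has a strict local maximum along $\Gamma$. In that case it is spanned
by a fundamental class, which is its own square.

Call $\alpha$ {\em discrete} if it has only finitely many closed orbits below
any given period. From now on $\alpha$ is discrete or Besse. A {\em family} of
period $T>0$ is a connected component $\Gamma$ of the fixed set of $\phi^T$,
and $\Gamma^k$ is the same set regarded with period $kT$. For discrete forms,
families are just closed orbits. A family defines an isolated fixed set for
every radial Hamiltonian of slope greater than $T$. We write $SH^\loc(\Gamma)$
for its local homology. By (F3) and (F4) there is an exact sequence
\begin{equation}\label{eq:les}
   \dots\to SH_d^{T-\eps}\to SH_d^{T+\eps}\to\bigoplus_\Gamma
   SH_d^\loc(\Gamma)\to SH_{d-1}^{T-\eps}\to\dots,
\end{equation}
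where $\Gamma$ runs over the families of period $T$. In particular, if
$a\in SH_d(W)$ and $T(a)>0$, then some family of period $T(a)$ has
$SH_d^\loc(\Gamma)\neq0$.

The index estimate of~\cite{SZ} says that
\begin{equation}\label{eq:index}
   SH_d^\loc(\Gamma)\ne0\quad\Longrightarrow\quad
   \hmu(\Gamma)-2n\le d\le\hmu(\Gamma).
\end{equation}
The same bounds hold for the degrees of the orbits into which $\Gamma$ splits
under a small perturbation. We call $\Gamma$ {\em maximal} if
$SH^\loc_d(\Gamma)\ne0$ for $d=\hmu(\Gamma)$. The estimate is strict as soon as
the linearized return map has an eigenvalue different from $1$, so the return
map of a maximal family is unipotent.

\begin{lemma}\label{lem:local}
If $\Gamma$ is maximal, then its local homology in degree $\hmu(\Gamma)$ is
spanned by a single class $[\Gamma]$. The family $\Gamma^2$ is maximal as well,
and $[\Gamma]\cdot[\Gamma]=[\Gamma^2]$. For a Besse form, $Y$ is a maximal
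family at every integer period.
\end{lemma}

\begin{proof}
Discrete forms are treated in Section~\ref{ssec:gen}. For a Besse form the
return maps have finite order, so a maximal family has trivial return map and
is all of $Y$. Conversely, let $Y$ be a family of period $T$ and let
$h'(r_0)=T$. Near $\{r_0\}\times Y$, the time-one map of $H$ is that of
$K=h(r)-Tr$, which has a strict minimum along $\{r_0\}\times Y$. Scale $K$ down
and apply (F5). The linearizations stay unipotent, so Morse degree $2n$
corresponds to degree $\hmu$.
\end{proof}

\begin{lemma}\label{lem:square}
Let $x\in SH_d^{T+\eps}$, and let $a$ be its image in $SH_d(W)$. Suppose that
the image of $x$ in the local homology at period $T$ is a nonzero sum of
classes $[\Gamma]$ of maximal families. Suppose also that, for every $j\ge0$,
no family of period greater than $2^jT$ has local homology in degree $2^jd+1$.
Then $T(a^{2^j})=2^jT$ for all $j\ge0$.
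\end{lemma}

\begin{proof}
By (F4) and Lemma~\ref{lem:local}, the image of $x^{2^j}$ in the local homology
at period $2^jT$ is the sum of the classes $[\Gamma^{2^j}]$, which is not zero.
So $x^{2^j}$ does not come from a slope below $2^jT$. By~\eqref{eq:les} and the
second hypothesis, the map from $SH^{2^jT+\eps}$ to $SH_*(W)$ is injective in
degree $2^jd$. Hence $a^{2^j}$ does not come from such a slope either.
\end{proof}

Products for periodic Reeb flows were studied in~\cite{Ue}. We need the
following statement, for which we give a direct proof.

\begin{theorem}\label{thm:besse}
In case {\rm (i)} of Theorem~\ref{thm:main}, the ring $SH_*(W)$ contains a
class of negative degree which is not nilpotent. In case {\rm (ii)}, the space
$SH_0(W)$ is infinite dimensional.
\end{theorem}

\begin{proof}
We compute with the Besse form. Its periods are rational, and a family of
period $T$ has mean index $T\Delta$.

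\smallskip
{\bf Step 1:} Consider case (ii). All families are Morse--Bott. The linearized
flow along an orbit of $\Gamma$ is homotopic, with fixed ends, to a path of
unitary matrices, say with rotation numbers $\beta_1,\dots,\beta_{n-1}$. Then
$$
   \hmu(\Gamma)=2\sum\beta_i,\qquad
   SH^\loc_{d(\Gamma)-j}(\Gamma)=H^j(\Gamma;\Z/2),\qquad
   d(\Gamma)=2\sum\lfloor\beta_i\rfloor.
$$
As $\hmu(\Gamma)=0$, we get $d(\Gamma)=0$ if $\Gamma=Y$, and $d(\Gamma)\le-2$
otherwise. Since $H^1(Y;\Z/2)=0$, no family has local homology in degree $1$ or
$-1$. Every integer period contributes one class in degree $0$.
By~\eqref{eq:les}, the maps between the spaces $SH_0^\sigma$ are injective and
$\dim SH_0^{k+\eps}\ge k-\dim H^1(W;\Z/2)$. This proves the second assertion.

\smallskip
{\bf Step 2:} In case (i) we first construct a cycle. Let $H$ be radial with
irrational slope $\sigma>1$. Let $\Gamma=Y$ be the family of period $1$, and
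put $c=g(1)$. Choose $\eta>0$ such that $H$ has no action in $[c-3\eta,c)$. Fix
$k=2^m$ with
$$
   k\eta>4n/|\Delta|+1,
$$
and perturb $H,2H,\dots,kH$ slightly so that they become nondegenerate.

Let $x_0$ be a chain of orbits near $\Gamma$ representing $[\Gamma]$. Then
$\p x_0$ has action below $c-2\eta$. Define
$$
   x_{j+1}=x_jx_j+x_j\cup_1\p x_j .
$$
Since we work mod $2$, (F2) gives $\p x_{j+1}=\p x_j\cup_1\p x_j$. For a small
enough perturbation, induction shows that $\p x_j$ has action below
$2^j(c-\eta)$ for $j\le m$. The correction term $x_j\cup_1\p x_j$ therefore
lies below the window at $2^{j+1}c$. By (F4) and Lemma~\ref{lem:local}, $x_j$
represents $[\Gamma^{2^j}]$ in the window at $2^jc$.

The chain $\p x_m$ has degree $k\Delta-1$. By~\eqref{eq:index}, an orbit of
this degree comes from a period $T\ge k-2n/|\Delta|$. Here the constant orbits
count as $T=0$. Since $g'\le2$, its action is at least $kc-4n/|\Delta|$, up to
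the perturbation. This exceeds $k(c-\eta)$, so $\p x_m=0$.

\smallskip
{\bf Step 3:} The cycle $x_m$ defines a class in $SH^{k+\eps}_{k\Delta}$ with
local image $[\Gamma^k]$. A family of period greater than $2^jk$ has mean index
less than $2^jk\Delta$. By~\eqref{eq:index} it has no local homology in degree
$2^jk\Delta+1$. So Lemma~\ref{lem:square} applies, and the resulting class
$a\in SH_{k\Delta}(W)$ satisfies $a^{2^j}\neq0$ for all $j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to prove Theorem~\ref{thm:finite}. We first describe a maximal orbit
by a generating function, and then show that such orbits cannot carry
arbitrarily high powers of a class. Throughout this section $\alpha$ is
discrete.

\subsection{Generating functions}\label{ssec:gen}

Let $H$ be radial with time-one map $\Phi$. Let $\Gamma$ be a maximal orbit
whose period is less than the slope of $H$. We view $\Gamma$ as an embedded
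circle of fixed points of $\Phi$ in $\hW$, and denote its action by $c$.

\begin{lemma}\label{lem:gen}
For every small $\eps>0$ there are standard symplectic coordinates
$w=(\theta,v)\in\R/\ell\Z\times\R^{2n-1}$ near $\Gamma=\{v=0\}$, and a function
$F$ near $\Gamma$, such that
\begin{equation}\label{eq:gen}
   \Phi(w)-w=-X_F\Bigl(\frac{w+\Phi(w)}{2}\Bigr),\qquad \|D^2F\|\le\eps.
\end{equation}
Moreover, $F=0$ on $\Gamma$, while $F<0$ and $dF\ne0$ off $\Gamma$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the $m$-th iterate of a simple orbit with linearized flow
$\Psi(t)$ on $\xi$ and return map $P$. Then $P^m$ is unipotent, so the
semisimple part of $P$ has finite order. The conjugacy class of a symplectic
matrix contains its semisimple part in its closure. Hence, in a suitable
symplectic basis, $P$ is as close as we like to a unitary matrix of order
dividing $m$. Join the identity to $P$ by a path $C(t)$ of symplectic matrices
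close to $U(n-1)$. Then $C(t)\Psi(t)^{-1}$ trivializes $\xi$ along $\Gamma$. In
this trivialization $D\Phi|_\xi=C(t)P^mC(t)^{-1}$, which is uniformly close to
the identity.

On the plane spanned by $R$ and $\p_r$, the map $D\Phi$ is a shear. We make the
shear small by rescaling the circle coordinate and its conjugate momentum. The
isotropic neighbourhood theorem extends these frames to symplectic coordinates,
in which $\Phi$ is $C^1$-close to the identity near $\Gamma$. So $\Phi$ has a
generating function $F$ as in~\eqref{eq:gen}. It is single valued because $dF$
vanishes along $\Gamma$, and we normalize it by $F|_\Gamma=0$. Its critical
points are the fixed points of $\Phi$, so it has none off $\Gamma$.

Now deform $\Phi$ through the maps generated by $\tau F$, with $\tau$
decreasing from $1$ to a small positive value. The time-one map of $-\tau F$
has a generating function $F^\tau$ with
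$$
   |dF^\tau-\tau\,dF|\le{\rm const}\cdot\tau^2|dF| .
$$
So we can continue by interpolating linearly between $\tau F$ and $F^\tau$
without creating critical points. All these maps are $C^1$-close to the
identity, so their squares have no additional fixed points. Their
linearizations along $\Gamma$ stay unipotent. By (F5), the local homology of
$\Gamma$ in degree $\hmu(\Gamma)$ is the local Morse homology of $F$ in degree
$2n$. Since it is nonzero, $F$ has a strict local maximum along $\Gamma$.
\end{proof}

The last paragraph, together with the statement about products in (F5), also
proves Lemma~\ref{lem:local} for discrete forms.

We will modify $\Phi$ by modifying $F$. Let $U=\{|v|<\varrho\}$ be a small
tube. Let $F'$ be a function which equals $F$ for $|v|\ge\varrho/2$ and has
$\|D^2F'\|\le1/2$. By~\eqref{eq:gen}, $F'$ generates a symplectomorphism
$\Phi[F']$ of $\hW$ which equals $\Phi$ outside $U$.

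Let $F_t$ be the straight path from $F$ to $F'$, parametrized monotonically so
that it is constant near $t=0$ and $t=1$. By the Hamilton--Jacobi equation, the
isotopy $\Phi^{-1}\Phi[F_t]$ is generated by $-\p_tF_t$ composed with a
diffeomorphism. Composing the flow of $H$ with this isotopy gives an admissible
Hamiltonian $G[F']$ with time-one map $\Phi[F']$. It depends continuously on
$F'$, agrees with $H$ outside a small neighbourhood of $\Gamma$, and has the
following properties.
\begin{itemize}
\item[(G1)] $\int_0^1\max|G[F']-H|\,dt=\max|F'-F|$, and $F'\ge F$ implies
$G[F']\le H$.
\item[(G2)] The fixed points of $\Phi[F']$ in $U$ are the critical points $w$
of $F'$, and their actions are $c+F'(w)$. Outside $U$, the fixed points and
their actions are those of $\Phi$.
\end{itemize}
For (G2), let $S(w)$ be the action of the time-one trajectory of $G[F']$
starting at $w$. Then $dS=\Phi[F']^*\lambda-\lambda$. So $S$ is determined by
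the time-one map and by its value at infinity, and it is unchanged on the
connected set $\hW\setminus U$. Inside $U$, it differs from $c+F'$, evaluated
at the midpoint of $w$ and its image, by terms which vanish at fixed points.

The same construction can be made at several maximal orbits at once, using
disjoint tubes.

\subsection{Powers of a class}\label{ssec:powers}

\begin{prop}\label{prop:drop}
Let $a\in SH_d(W)$ with $T=T(a)>0$. Suppose that every closed orbit $\Gamma$ of
period $T$ with $SH_d^\loc(\Gamma)\neq0$ has mean index $d$. Then $T(a^j)<jT$
for all sufficiently large $j$.
\end{prop}

\begin{proof}
We may assume that $a$ is not nilpotent. Let $H$ be radial with slope greater
than $T$, and put $c=g(T)$. By (F3), there is a class $x\in HF_d(H)$ which maps
to $a$ and has $c(x;H)=c$. Again by (F3), it is enough to show that
\begin{equation}\label{eq:goal}
   c(x^j;jH)<jc\qquad\text{for large }j.
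\end{equation}
The orbits of period $T$ with local homology in degree $d$ are maximal, and
there are finitely many of them. We apply Lemma~\ref{lem:gen} to each. In what
follows, $U$ is the union of their tubes and $F$ is the generating function on
this union.

\smallskip
{\bf Step 1:} We lower the maxima. Choose $\eps_0>0$ such that $c$ is the only
action of $H$ in $[c-\eps_0,c+\eps_0]$. Take $\varrho$ so small that
$|F|<\eps_0/2$ on $\overline U$. Choose cutoff functions $\chi$ and $\beta$ of
$|v|/\varrho$, with values in $[0,1]$, such that
$$
   \chi=\begin{cases}0,&|v|\le\varrho/4,\\ 1,&|v|\ge\varrho/2,\end{cases}
   \qquad
   \beta=\begin{cases}1,&|v|\le\varrho/16,\\ 0,&|v|\ge\varrho/8.\end{cases}
$$
Let $\delta>0$ be the minimum of $-F$ on $\{\varrho/16\le|v|\le\varrho\}$, and
put
$$
   F_\tau=\chi F-(1-\chi)\delta+\tau\delta\beta,\qquad \tau\in[0,1].
$$
We have $|F|\le\eps|v|^2$, $|dF|\le\eps|v|$ and $\delta\le\eps\varrho^2$. Hence
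$\|D^2F_\tau\|$ is bounded by a universal multiple of $\eps$. For small $\eps$
we may therefore define $G_\tau=G[F_\tau]$ and $\Phi_\tau=\Phi[F_\tau]$.

On $\overline U$ we have $F_0\le-\eta$ for some $0<\eta<\eps_0$. By (G2), the
only orbits of $G_0$ with action in $(c-\eta,c+\eps_0)$ are the unmodified
orbits of period $T$. These have no local homology in degree $d$. By (F4),
$c(x;G_0)$ does not lie in this interval. By (F1) and (G1), it differs from $c$
by less than $\eps_0$. Thus $c(x;G_0)\le c-\eta$, and (F2) gives
\begin{equation}\label{eq:low}
   c(x^j;G_0^{(j)})\le j(c-\eta).
\end{equation}

\smallskip
{\bf Step 2:} We claim that $F_1\ge F$. For $|v|\le\varrho/16$ we have
$F_1=0\ge F$. For $|v|\ge\varrho/16$ we have
$$
   F_1-F\ge(1-\chi)(-\delta-F)\ge0 .
$$
So $G_1\le H$ by (G1), and (F1) gives
\begin{equation}\label{eq:high}
   c(x^j;jH)\le c(x^j;G_1^{(j)}).
\end{equation}

\smallskip
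{\bf Step 3:} We compare $G_0$ with $G_1$, uniformly in $j$. Let
$V=\{|v|\le\varrho/6\}$. Each $F_\tau$ is constant for
$\varrho/8\le|v|\le\varrho/4$, so $\Phi_\tau$ is the identity there and
preserves $V$. Outside $V$, the map $\Phi_\tau$ does not depend on $\tau$.
Since $\hW\setminus V$ is connected, neither does its action function $S$.

As $n\ge2$, we can displace $V$ from itself inside $U$, by translating through
a distance $\varrho/2$ in a direction of $\xi$. Let $\psi_t$ be a compactly
supported Hamiltonian isotopy with $\psi_1(V)\cap V=\emptyset$, generated by
$D$. Put $e=\int_0^1\max|D|\,dt$. Let $\widetilde G_{\tau,j}$ generate the
composition of the flow of $G_\tau^{(j)}$ with $\psi_t$. Its time-one map is
$\Phi_\tau^j\circ\psi_1$.

Let $w$ be a fixed point of this map. Since $\Phi_\tau$ preserves $V$, we have
$w\in V$ if and only if $\psi_1(w)\in V$. Hence neither point lies in $V$, and
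the $\Phi_\tau$-orbit of $\psi_1(w)$ stays outside $V$. It follows that the
fixed points and their actions do not depend on $\tau$. By (F1), the function
$\tau\mapsto c(x^j;\widetilde G_{\tau,j})$ is continuous with values in a fixed
nowhere dense set. So it is constant. It differs from $c(x^j;G_\tau^{(j)})$ by
at most $e$, and therefore
\begin{equation}\label{eq:mid}
   c(x^j;G_1^{(j)})\le c(x^j;G_0^{(j)})+2e.
\end{equation}
Inequalities~\eqref{eq:high}, \eqref{eq:mid} and~\eqref{eq:low} combine to
$c(x^j;jH)\le jc-j\eta+2e$. This proves~\eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:finite} and~\ref{thm:main}}

Let $\alpha$ have finitely many simple closed orbits. Then $\alpha$ is
discrete. The ratio of mean index to period is invariant under iteration, so it
takes only finitely many values. We rule out two cases.

{\bf Case 1: }Some class $a$ of degree $d<0$ is not nilpotent.

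Put $T_k=T(a^k)$. This sequence is subadditive by (F2). Hence $T_k/k$ converges
to some $\kappa\ge0$, and
\begin{equation}\label{eq:action}
   T_k\ge k\kappa\qquad\text{for all }k.
\end{equation}
For $kd<-2n$ we have $SH^\eps_{kd}=0$, so $T_k>0$. Call a closed orbit $\Gamma$
a {\em carrier} of $a^k$ if it has period $T_k$ and
$SH^\loc_{kd}(\Gamma)\neq0$. Carriers exist by~\eqref{eq:les}, and
by~\eqref{eq:index} each of them satisfies
\begin{equation}\label{eq:degree}
   kd\le\hmu(\Gamma)\le kd+2n.
\end{equation}
Since the ratios $\hmu(\Gamma)/T_k$ are bounded, this shows that $\kappa>0$. It
also shows that these ratios converge to $d/\kappa$, uniformly in the choice of
carriers. There are only finitely many ratios, so for large $k$ every carrier
of $a^k$ satisfies
$$
   \hmu(\Gamma)=\frac{d}{\kappa}\,T_k .
$$
Now compare the order by action with the order by degree. Because $d<0$,
inequality~\eqref{eq:action} gives $\hmu(\Gamma)\le kd$,
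whereas~\eqref{eq:degree} gives $\hmu(\Gamma)\ge kd$. Thus, for all large $k$,
$$
   T_k=k\kappa,\qquad\hmu(\Gamma)=kd\quad\text{for every carrier of }a^k.
$$
Fix such a $k$. Then $a^k$ satisfies the hypothesis of
Proposition~\ref{prop:drop}, but $T(a^{jk})=jT(a^k)$ for all $j\ge1$. This is a
contradiction.

{\bf Case 2: }The space $SH_0(W)$ is infinite dimensional.

Choose $T_0$, not a period, such that every closed orbit of period greater than
$T_0$ has either $\hmu=0$ or $|\hmu|>2n+1$. By~\eqref{eq:index}, such an orbit
has no local homology in degree $1$. If it has local homology in degree $0$,
then $\hmu=0$ and the orbit is maximal.

As $SH^{T_0}$ is finite dimensional, there is a class $a\in SH_0(W)$ with
$T=T(a)>T_0$. Lift it to $x\in SH_0^{T+\eps}$. By~\eqref{eq:les}, the image of
$x$ in the local homology at period $T$ is not zero. Lemma~\ref{lem:square}
therefore gives $T(a^{2^j})=2^jT$ for all $j$. But $a$ satisfies the hypothesis
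of Proposition~\ref{prop:drop}, and we again have a contradiction.

This proves Theorem~\ref{thm:finite}. The ring $SH_*(W)$ does not depend on the
contact form, so Theorem~\ref{thm:main} follows from Theorems~\ref{thm:finite}
and~\ref{thm:besse}.\qed

\begin{remark}
Case 1 uses only that $\alpha$ is discrete and that the ratio of mean index to
period takes finitely many values. So if $\Delta<0$, this ratio takes
infinitely many values for every discrete contact form, and in particular for
every nondegenerate one. By contrast, it is constant for the flows on the
$3$-sphere characterized in~\cite{BCE}.
\end{remark}

\end{document}
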